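% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\NoRunningHeads

\topmatter
\title On harmonic maps into K\"ahler and Sasakian manifolds of negative sectional curvature\endtitle
\abstract
We ask whether strongly negative curvature can be weakened to negative sectional curvature in Siu's holomorphicity theorem. Let $B$ be a compact K\"ahler manifold of dimension $m\geq 2$ with strongly negative curvature, such as a ball quotient. We prove that a convex cocompact harmonic map from $B$ to a complete negatively curved K\"ahler manifold of dimension $n<2m$ is holomorphic or antiholomorphic. For every $n\geq 2m$ this is false: there is a harmonic homotopy equivalence, not even pluriharmonic, from $B$ to a Stein manifold with a complete K\"ahler metric of pinched negative curvature. We also construct complex manifolds which carry a complete K\"ahler metric of pinched negative curvature but no K\"ahler metric of strongly negative curvature. The same threshold governs $(H,\widetilde H)$-harmonic maps between regular Sasakian manifolds. The targets in our counterexamples are noncompact, and Yau's rigidity conjecture for compact manifolds is not settled here.
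\endabstract
\endtopmatter

\document
\heading{\bf Introduction}\endheading

Let $f:Y\to X$ be a harmonic map between K\"ahler manifolds, with $Y$ compact. We call $f$ $\pm$holomorphic if it is holomorphic or antiholomorphic. Siu [Si] proved that $f$ is $\pm$holomorphic if it has real rank at least four somewhere and $X$ has strongly negative curvature. He stated this for compact $X$, but his proof integrates only over $Y$. A Bochner formula first shows that $f$ is pluriharmonic (see also [Sam]), and a pointwise argument then gives holomorphicity. Together with the existence theorem of Eells and Sampson [ES], this yields the strong rigidity of compact K\"ahler manifolds with strongly negative curvature.

These two ingredients require different hypotheses. Existence and uniqueness of harmonic maps need only negative sectional curvature, and Yau conjectured that this should suffice for rigidity as well ([Yau, Problem 37]). In dimension two, negative and strongly negative curvature coincide and the conjecture holds ([Zh1], [Zh2, Theorem 9.26]). In higher dimensions it is open, and the difficulty is that Siu's method has no known extension to targets of negative sectional curvature (cf. [Yan]). The same gap appears in Sasakian geometry. Dong [Do] produces $(H,\widetilde H)$-harmonic maps when the target has non-positive horizontal sectional curvature, but needs a Siu type condition to prove that they are $(H,\widetilde H)$-holomorphic.

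In this paper we show that Siu's theorem fails under negative sectional curvature alone, and we find exactly when it survives for convex cocompact maps. Let $B$ be a compact K\"ahler manifold of dimension $m\geq2$ with strongly negative curvature. Compact ball quotients are examples, and so is every negatively curved compact K\"ahler surface. Let $X$ be a complete K\"ahler manifold of dimension $n$ with sectional curvature bounded above by a negative constant. When $X$ is compact, a map $B\to X$ is convex cocompact if it induces a quasi-isometric embedding of fundamental groups (see Definition 1.2 for the general case). Our main result, Theorem 5.6, states that {\it all convex cocompact harmonic maps from $B$ to all such $X$ are $\pm$holomorphic if and only if}
$$
n\leq 2m-1.\tag0.1
$$
When $n\geq2m$, the counterexample is a Stein manifold with pinched negative curvature. The harmonic map is an embedding and a homotopy equivalence, and it is not pluriharmonic. Thus the Bochner step of Siu's argument already fails.

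We do not prove or disprove Yau's conjecture. Our counterexamples have noncompact targets, and for $n=m$ the positive result reduces to Siu's. The counterexamples do show that a proof of the conjecture by harmonic maps must use the dimension or the compactness of the target, in addition to its curvature. The positive result applies to compact targets, and confirms a consequence of the conjecture in all dimensions (Corollary 5.5).

Several ideas come from earlier work. The bound (0.1) is that of Le Potier's vanishing theorem [LP], of which our positive result is a nonlinear counterpart. It also occurs in the theorem of Cao and Mok [CM] on immersions between ball quotients. Holomorphic convexity of convex cocompact quotients is used in [DK] and [Sar]. Our examples combine Jouanolou's affine bundle [Jo], metrics of Calabi's type [Ca], and the logarithmic potentials of [Kl] and [CY]. Related curvature computations appear in [HCWZ] for disc bundles in line bundles, and in [Wa] for the bisectional curvature of vector bundles.

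The paper is arranged as follows. Section 1 fixes the curvature conventions and recalls the classical results that we use. In Section 2 we complete the metric of a strictly convex K\"ahler domain while keeping its sectional curvature negative. In Section 3 we prove that a holomorphic vector bundle over a negatively curved base contains a complete negatively curved K\"ahler tube exactly when it is Griffiths negative. This is a K\"ahler version of a theorem of Anderson [An]. In Section 4 we deform such a tube to obtain the counterexamples, and we show that the undeformed tube has no strongly negative K\"ahler metric at all. Section 5 proves holomorphicity in the range (0.1). Section 6 transfers both results to Sasakian manifolds.

\heading{\bf 1. Curvature conditions on K\"ahler manifolds}\endheading

All manifolds are connected, and the dimension of a complex manifold means its complex dimension. For a K\"ahler metric $g$ with K\"ahler form $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$, set
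$$
P_{i\bar jk\bar l}=\partial_k\partial_{\bar l}g_{i\bar j}-g^{p\bar q}\,\partial_kg_{i\bar q}\,\partial_{\bar l}g_{p\bar j}.\tag1.1
$$
This is the negative of the curvature tensor. It defines a Hermitian form on $T^{1,0}\otimes T^{0,1}$ by
$$
Q_g(\zeta)=P_{i\bar jk\bar l}\,\zeta^{i\bar j}\,\overline{\zeta^{l\bar k}}.
$$
If $U_a=Z_a+\overline{W}_a$ with $Z_a,W_a\in T^{1,0}$, the K\"ahler symmetries give
$$
\langle R(U_1,U_2)\overline U_2,\overline U_1\rangle=-Q_g(Z_1\otimes\overline W_2-Z_2\otimes\overline W_1).\tag1.2
$$

\definition{Definition 1.1 ([Si])} The metric $g$ has strongly negative curvature at $x$ if $Q_g(\zeta)>0$ for every nonzero tensor $\zeta$ at $x$ of rank at most two.
\enddefinition

Let $\Cal S$ be the closed cone of Hermitian tensors $\zeta$ with at most one positive and at most one negative eigenvalue. It does not depend on the metric. We say that $g$ has pinched negative curvature if its sectional curvature lies between two negative constants.

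\proclaim{Lemma 1.1} The sectional curvature is negative at a point if and only if $Q_g>0$ on $\Cal S\setminus\{0\}$ there. It is pinched negative if and only if $c|\zeta|_g^2\leq Q_g(\zeta)\leq C|\zeta|_g^2$ on $\Cal S$ for some constants $c,C>0$.
\endproclaim
\demo{Proof} To real vectors $U_a=Z_a+\overline Z_a$ we attach
$$
\zeta=\sqrt{-1}(Z_1\otimes\overline Z_2-Z_2\otimes\overline Z_1)=\tfrac12(Z_-\otimes\overline Z_--Z_+\otimes\overline Z_+),\tag1.3
$$
where $Z_\pm=Z_1\pm\sqrt{-1}Z_2$. These tensors fill out $\Cal S$, and $\zeta=0$ exactly when $U_1,U_2$ are dependent. If $U_1,U_2$ are orthonormal, then $\frac12\leq|\zeta|_g^2\leq1$, and by (1.2) their plane has curvature $-Q_g(\zeta)$. \qed
\enddemo

A map $f$ from a K\"ahler manifold is pluriharmonic if the $(1,1)$-part of $\nabla df$ vanishes. A $\pm$holomorphic map between K\"ahler manifolds is pluriharmonic, hence harmonic. We shall use the following classical results.

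\proclaim{Theorem 1.2 ([ES], [Har], [Si])}
\newline (a) Every map between compact Riemannian manifolds, with non-positively curved target, is homotopic to a harmonic map.
\newline (b) Two homotopic harmonic maps from a compact manifold to a complete manifold of negative curvature coincide, unless their images lie in a point or a closed geodesic.
\newline (c) A harmonic map between compact K\"ahler manifolds is $\pm$holomorphic if the target has strongly negative curvature and the real rank is at least four at some point.
\newline (d) A harmonic map between K\"ahler manifolds which is holomorphic on a nonempty open set is holomorphic everywhere.
\endproclaim

\definition{Definition 1.2} Let $B$ be compact, and let $X$ be complete with sectional curvature bounded above by a negative constant. A continuous map $f:B\to X$ is convex cocompact if $f_*:\pi_1(B)\to\pi_1(X)$ is injective and its image acts cocompactly on a nonempty closed convex invariant subset of the universal cover $\widetilde X$.
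\enddefinition

\remark{Remark 1.1} If $X$ has pinched negative curvature, the second condition holds whenever an orbit map $\pi_1(B)\to\widetilde X$ is a quasi-isometric embedding. Indeed, the orbit is then quasiconvex, and so it is at finite distance from its convex hull [Bo, \S2.5].
\endremark

\heading{\bf 2. Complete K\"ahler metrics on convex domains}\endheading

\proclaim{Theorem 2.1} Let $(W,g)$ be a K\"ahler manifold of dimension $n\geq2$, let $r\in C^\infty(W)$, and let $\Omega=\{r<0\}$ be a relatively compact domain. Suppose that $g$ has negative sectional curvature on $\overline\Omega$, and that $dr\neq0$ and $\nabla^2r>0$ at every point of $\partial\Omega$. Then for all small $\varepsilon>0$,
$$
\omega_\varepsilon=\omega-\varepsilon\sqrt{-1}\,\partial\bar\partial\log(-r)\tag2.1
$$
defines a complete K\"ahler metric $G$ on $\Omega$ with pinched negative curvature.
\endproclaim

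For fixed $\varepsilon$, the behaviour of such a metric at the boundary is classical ([Kl], [CY]). What has to be controlled here is the transition from $g$ to that boundary regime, uniformly in $\varepsilon$.

Fix a compact collar $U$ of $\partial\Omega$ in $\overline\Omega$ on which $dr\neq0$ and $\nabla^2r>0$. The Levi form $L=(r_{i\bar j})$ is positive on $U$. Norms without a subscript are taken with respect to $L$. The constants $c,C>0$, and those in $O(\cdot)$, are independent of $\varepsilon$ and of the point. Fix $x\in U\cap\Omega$ and set
$$
s=-r(x),\qquad t=\varepsilon/s,\qquad u=\varepsilon/s^2,\qquad h=g+tL.
$$
Here $t$ is regarded as a constant, so $h$ is a K\"ahler metric on $U$. Let $S=(\nabla^h_i\nabla^h_kr)$, and let $\|S\|$ be its norm as a bilinear form. The metrics $(1+t)^{-1}(g+tL)$, $0\leq t\leq\infty$, form a compact family. Hence $S$ and $\nabla^hL$ are uniformly bounded, and
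$$
|Q_h(\zeta)|\leq C(1+t)|\zeta|^2.\tag2.2
$$

Choose an $h$-orthonormal basis $v_1,\dots,v_{n-1}$ of $\ker\partial r\subset T^{1,0}_x$. Let $v_n$ be $h$-orthogonal to this kernel, with $\partial r(v_n)=1$. Then $|v_n|\leq C$. Put $\ell^\alpha=L(\cdot,\bar v_\alpha)$, and define a Hermitian form $\vartheta$ and a number $\gamma\in(0,1)$ by
$$
\vartheta(Z)=t\sum_{\alpha<n}|\ell^\alpha(Z)|^2,\qquad \gamma=\frac{|v_n|_h^2}{u+|v_n|^2_h}.
$$
The sum is the supremum of $|L(Z,\bar v)|^2$ over $h$-unit vectors $v\in\ker\partial r$. We have $h\geq tL$ and $cL\leq h\leq C(1+t)L$, and therefore
$$
\gathered
0\leq\vartheta(Z)\leq\min(1,Ct)|Z|^2,\qquad \gamma\leq Cs\frac{1+t}t,\\
\vartheta(Z)\geq \frac{ct}{1+t}\big(|Z|^2-C|\partial r(Z)|^2\big).
\endgathered\tag2.3
$$
For the last inequality, take $v$ parallel to the $L$-orthogonal projection of $Z$ to $\ker\partial r$.

For a Hermitian tensor $\zeta$ at $x$, set
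$$
\gathered
a=s^{-1}\zeta^{i\bar j}r_ir_{\bar j},\qquad w^i=s^{-1/2}\zeta^{i\bar j}r_{\bar j},\qquad \tau=L_{i\bar j}\zeta^{i\bar j},\\
\sigma=S_{ik}\overline{S_{jl}}\,\zeta^{i\bar j}\zeta^{k\bar l},\qquad y=2\tau-\vartheta_{i\bar j}\zeta^{i\bar j}.
\endgathered
$$
The symbol $\Cal E$ stands for any term of size $O\big(\sqrt s\,|w|(|a|+|\zeta|)\big)$.

\proclaim{Lemma 2.2} At $x$ we have $Q_G(\zeta)=Q_h(\zeta)+u\,(F_1+F_2+\Cal E)$, where
$$
\aligned
F_1&=(2+4\gamma)a^2+2ay+\tau^2+|\zeta|^2+\gamma\sigma,\\
F_2&=4|w|^2-2\vartheta(w)+4\gamma\operatorname{Re}S(w,w).
\endaligned
$$
\endproclaim
\demo{Proof} We have $G_{i\bar j}=h_{i\bar j}+\partial_i\partial_{\bar j}\psi(r)$, where $\psi(r)=-\varepsilon\log(-r)-tr$. At $r=-s$, the first four derivatives of $\psi$ are $0$, $u$, $2u/s$ and $6u/s^2$. Use holomorphic coordinates which are normal for $h$ at $x$. Then at $x$ we have $r_{ik}=S_{ik}$, $r_{ik\bar j}=\nabla^h_kL_{i\bar j}$ and $G_{i\bar j}=h_{i\bar j}+ur_ir_{\bar j}$. The chain rule gives
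$$
\aligned
\zeta^{i\bar j}\zeta^{k\bar l}\partial_k\partial_{\bar l}G_{i\bar j}=Q_h(\zeta)+u\big\{&6a^2+4a\tau+4|w|^2+4\operatorname{Re}S(w,w)\\
&+\tau^2+|\zeta|^2+\sigma+\Cal E\big\}.
\endaligned\tag2.4
$$
Here $\Cal E$ comes from the four terms containing a third derivative of $r$. Similarly
$$
\partial_kG_{i\bar q}=\frac{2u}sr_ir_kr_{\bar q}+u\big(S_{ik}r_{\bar q}+r_iL_{k\bar q}+r_kL_{i\bar q}\big).
$$

The vectors $v_\alpha$ are $G$-orthogonal. Hence the second term of (1.1), contracted with $\zeta^{i\bar j}\zeta^{k\bar l}$, equals
$$
\sum_{\alpha=1}^n|v_\alpha|_G^{-2}\,\Gamma^\alpha_{ik}\overline{\Gamma^\alpha_{jl}}\,\zeta^{i\bar j}\zeta^{k\bar l},\qquad \Gamma^\alpha_{ik}=\partial_kG_{i\bar q}\,\overline{v_\alpha^q}.
$$
For $\alpha<n$ we have $|v_\alpha|_G=1$ and $\Gamma^\alpha_{ik}=u(r_i\ell^\alpha_k+r_k\ell^\alpha_i)$. Since $us=t$, these indices contribute
$$
u\big\{2a\,\vartheta_{i\bar j}\zeta^{i\bar j}+2\vartheta(w)\big\}.\tag2.5
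$$
For $\alpha=n$ we have $|v_n|_G^{-2}=(1-\gamma)/u$ and
$$
\Gamma^n_{ik}=u\big(2s^{-1}r_ir_k+S_{ik}+r_i\ell^n_k+r_k\ell^n_i\big).
$$
The covector $\ell^n$ is bounded, so the terms containing it are errors. This index contributes
$$
u(1-\gamma)\big\{4a^2+4\operatorname{Re}S(w,w)+\sigma+\Cal E\big\}.\tag2.6
$$
Subtracting (2.5) and (2.6) from (2.4) proves the lemma. \qed
\enddemo

Now let $\zeta\in\Cal S$. Write $\zeta=\lambda_1e_1\otimes\bar e_1-\lambda_2e_2\otimes\bar e_2$, where $\lambda_i\geq0$ and $e_1,e_2$ are $L$-orthonormal. Put $\vartheta_i=\vartheta(e_i)\in[0,1]$ and $b=a+y/(2+4\gamma)$. Note that $|a-b|\leq C|\zeta|$.

\proclaim{Lemma 2.3} With $\Pi=(1-\vartheta_1)(1-\vartheta_2)$, we have
$$
F_1\geq2b^2+\tfrac13(\vartheta_1\lambda_1^2+\vartheta_2\lambda_2^2)+2\lambda_1\lambda_2\big(\Pi-\gamma\|S\|^2\big).
$$
\endproclaim
\demo{Proof} Set $D=\tau^2+|\zeta|^2=2\lambda_1^2-2\lambda_1\lambda_2+2\lambda_2^2$, so that $D\geq2\lambda_1\lambda_2$. Since $y=(2-\vartheta_1)\lambda_1-(2-\vartheta_2)\lambda_2$, we find
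$$
\aligned
D-\tfrac12y^2&=\sum_i(2\vartheta_i-\tfrac12\vartheta_i^2)\lambda_i^2+(2\Pi-\vartheta_1\vartheta_2)\lambda_1\lambda_2\\
&\geq\sum_i\vartheta_i\lambda_i^2+2\Pi\lambda_1\lambda_2 .
\endaligned
$$
Moreover $\sigma\geq-2\lambda_1\lambda_2|S(e_1,e_2)|^2$. Completing the square in $a$ gives
$$
F_1=(2+4\gamma)b^2+\frac{(D-\frac12y^2)+2\gamma D}{1+2\gamma}+\gamma\sigma .
$$
The lemma follows, because $1+2\gamma\leq3$ and $(\Pi+2\gamma)/(1+2\gamma)\geq\Pi$. \qed
\enddemo

\demo{Proof of Theorem 2.1} We first find $s_0>0$, independent of $\varepsilon$, such that $Q_G>0$ on $\Cal S\setminus\{0\}$ whenever $s\leq s_0$.

{\it Step 1: small $t$.} For $t=0$, the condition $\nabla^2r>0$ means that $|S(Z,Z)|<|Z|^2$ for $Z\neq0$. Since $S$ is symmetric, this says that $\|S\|<1$. By compactness and (2.3), there are $k<1$ and $c_0,t_1>0$ such that, for $t\leq t_1$,
$$
\|S\|\leq k,\qquad\vartheta\leq(1-k)L,\qquad Q_h(\zeta)\geq c_0|\zeta|^2\ \text{ on }\Cal S.
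$$
Then $\Pi\geq k^2$, so $F_1\geq2b^2$. Also $F_2\geq2(1-k)|w|^2$, and
$$
|\Cal E|\leq(1-k)|w|^2+C_1s(b^2+|\zeta|^2).
$$
If $C_1s\leq2$, Lemma 2.2 and $us=t$ yield $Q_G(\zeta)\geq(c_0-C_1t)|\zeta|^2$. Fix $t_0\in(0,t_1]$ with $C_1t_0<c_0$. This settles the case $t\leq t_0$.

{\it Step 2: $t\geq t_0$.} Constants may now depend on $t_0$. By (2.2) and (2.3),
$$
\gamma\leq Cs,\qquad|Q_h(\zeta)|\leq Cus|\zeta|^2,\qquad F_2\geq(2-Cs)|w|^2.
$$
We have $\sum_i\lambda_i^2|\partial r(e_i)|^2=s|w|^2$, so (2.3) also gives $\sum_i\vartheta_i\lambda_i^2\geq c|\zeta|^2-Cs|w|^2$. Lemmas 2.2 and 2.3 now imply
$$
u^{-1}Q_G(\zeta)\geq2b^2+(2-Cs)|w|^2+(c-Cs)|\zeta|^2-C\sqrt s\,|w|(|b|+|\zeta|).
$$
Thus, if $s_0$ is small and $s\leq s_0$,
$$
cu(a^2+|w|^2+|\zeta|^2)\leq Q_G(\zeta)\leq Cu(a^2+|w|^2+|\zeta|^2).\tag2.7
$$
The upper bound is immediate from Lemma 2.2.

{\it Step 3.} On the compact set $\{r\leq-s_0\}$, the forms $\omega_\varepsilon$ converge smoothly to $\omega$ as $\varepsilon\to0$. So for small $\varepsilon$, $G$ is a K\"ahler metric of negative curvature on all of $\Omega$. It is complete, because $G\geq\varepsilon r^{-2}\partial r\otimes\bar\partial r$ on $U\cap\Omega$.

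Fix such an $\varepsilon$. Outside a compact subset of $\Omega$ we have $s\leq s_0$ and $t\geq t_0$. There $h$ is comparable to $tL$, and
$$
|\zeta|_G^2=|\zeta|_h^2+2t|w|_h^2+t^2a^2
$$
is comparable to $t^2(a^2+|w|^2+|\zeta|^2)$. Since $t^2=\varepsilon u$, (2.7) and Lemma 1.1 show that the curvature is pinched. \qed
\enddemo

\heading{\bf 3. Negatively curved tubes in vector bundles}\endheading

Let $(B,\omega_B)$ be a compact K\"ahler manifold of negative sectional curvature, and let $p:E\to B$ be a Hermitian holomorphic vector bundle of positive rank. We identify $B$ with the zero section. In normal coordinates $z^i$ and a normal frame at a point of $B$,
$$
|v|^2=\sum_\alpha|v^\alpha|^2+\Theta_{i\bar j\alpha\bar\beta}z^i\bar z^jv^\alpha\bar v^\beta+O(|z|^3|v|^2),\tag3.1
$$
where $\Theta$ is the negative of the Chern curvature. For $\eta\in T^{1,0}B\otimes\overline E$, put
$$
\Theta[\eta]=\Theta_{i\bar j\alpha\bar\beta}\,\eta^{i\bar\beta}\,\overline{\eta^{j\bar\alpha}}.
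$$
The bundle is Griffiths negative if $\Theta[\eta]>0$ for all $\eta$ of rank one. Let $g_0$ be the K\"ahler metric defined near $B$ by
$$
\omega_0=p^*\omega_B+\sqrt{-1}\,\partial\bar\partial\big(|v|^2+\tfrac\lambda4|v|^4\big).\tag3.2
$$
It induces the given metric on $B$. The zero section is totally geodesic, being the fixed set of the isometry $v\mapsto-v$.

\proclaim{Proposition 3.1} Suppose that $E$ is Griffiths negative and that $\lambda$ is large.
\newline (i) The metric $g_0$ has negative sectional curvature near $B$.
\newline (ii) If $B$ has strongly negative curvature at $b_0$ and $\Theta[\,\cdot\,]$ is positive definite at $b_0$, then $g_0$ has strongly negative curvature at $b_0$.
\newline (iii) If $d$ is the $g_0$-distance to $B$, then $\nabla^2d^2>0$ wherever $d$ is positive and small.
\endproclaim
\demo{Proof} Decompose a tensor $\zeta$ at a point of $B$ into the blocks
$$
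\zeta'=(\zeta^{i\bar j}),\quad\zeta''=(\zeta^{\alpha\bar\beta}),\quad\eta_1=(\zeta^{i\bar\beta}),\quad\eta_2=\big(\overline{\zeta^{\beta\bar i}}\big).
$$
The potential of (3.2) has no cubic terms, so its quartic terms give the curvature:
$$
Q_{g_0}(\zeta)=Q_B(\zeta')+\Theta[\eta_1]+\Theta[\eta_2]+2\operatorname{Re}\big(\Theta_{i\bar j\alpha\bar\beta}\zeta^{i\bar j}\overline{\zeta^{\beta\bar\alpha}}\big)+\tfrac\lambda2\big(|\zeta''|^2+|\operatorname{tr}\zeta''|^2\big).
$$
By compactness, this is positive on the nonzero elements of a closed cone for large $\lambda$, provided that it is positive on those with $\zeta''=0$. For such elements only the first three terms remain. Assertion (ii) follows at once, since $\zeta'$ has rank at most two whenever $\zeta$ does.

For (i), write $\zeta\in\Cal S$ as in (1.3). The equation $\zeta''=0$ says that the vertical parts of $Z_1$ and $Z_2$ are linearly dependent over $\Bbb R$. A real rotation of the pair $(Z_1,Z_2)$ leaves $\zeta$ unchanged, so we may assume that $Z_2$ is tangent to $B$. Then $\zeta'\in\Cal S$, and $\eta_1=\eta_2$ has rank at most one. The three terms are therefore nonnegative, and they vanish together only if $\zeta=0$.

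For (iii), let $V\neq0$ be orthogonal to $\nabla d$ at distance $d_0$ from $B$. It is the value at $d_0$ of a Jacobi field $J$ perpendicular to the normal geodesic $c$. As $B$ is totally geodesic, $J$ can be taken with $\langle J,J'\rangle(0)=0$. Hence
$$
\nabla^2d\,(V,V)=\int_0^{d_0}\big(|J'|^2-\langle R(J,\dot c)\dot c,J\rangle\big)>0,
$$
which gives (iii). \qed
\enddemo

\proclaim{Theorem 3.2} Let $E$ be a holomorphic vector bundle over a compact K\"ahler manifold of negative sectional curvature. Then some neighborhood of the zero section has a complete K\"ahler metric of pinched negative curvature if and only if $E$ admits a Griffiths negative metric.
\endproclaim
\demo{Proof} If $E$ is Griffiths negative, apply Theorem 2.1 to $g_0$ and $r=d^2-\delta^2$, with $\delta$ small. Conversely, negative sectional curvature implies negative bisectional curvature. So $TE|_B$ is Griffiths negative, and the same holds for its holomorphic subbundle $E$. \qed
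\enddemo

\heading{\bf 4. Non-holomorphic harmonic maps}\endheading

Throughout this section, $B$ is a compact K\"ahler manifold of dimension $m\geq2$ with negative sectional curvature, and $n\geq2m$.

\proclaim{Lemma 4.1} Let $b_0\in B$. There is a Griffiths negative bundle $E\to B$ of rank $n-m$ with the following properties.
\newline (i) The form $\Theta[\,\cdot\,]$ is positive definite at $b_0$.
\newline (ii) There is a holomorphic affine bundle $\Cal A\to B$, modelled on $E$, whose total space is an affine variety. In particular $H^1(B,E)\neq0$.
\endproclaim
\demo{Proof} The canonical bundle of $B$ is positive, so $B$ is projective and there is a finite morphism $\pi:B\to\Bbb P^m$. Set $\Lambda=\pi^*\Cal O(-1)$ and
$$
E=\pi^*\Omega^1_{\Bbb P^m}\oplus\Lambda^{\oplus(n-2m)}=\pi^*\big(\Omega^1_{\Bbb P^m}(1)\oplus\Cal O^{\oplus(n-2m)}\big)\otimes\Lambda .
$$
By the Euler sequence, the first factor on the right is a subbundle of a trivial bundle. It is therefore Griffiths seminegative. The dual of $\Lambda$ is ample, so $\Lambda$ has a metric of negative curvature. Thus $E$ is Griffiths negative.

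Take coordinates $z$ centered at $b_0$ and a cutoff function $\chi$ equal to one near $b_0$. Multiply the metric of $\Lambda$ by $e^\phi$, where $\phi=\kappa\chi\log(|z|^2+\kappa')$. Then $\sqrt{-1}\partial\bar\partial\phi\geq-C\kappa\,\omega_B$, uniformly for $0<\kappa'\leq1$. For small $\kappa$, the bundle $E$ thus stays Griffiths negative. At $b_0$ the Levi form of $\phi$ is $\kappa/\kappa'$ times the Euclidean one, so (i) holds when $\kappa'$ is small enough.

Let $\Cal J$ be the set of pairs consisting of a line $\ell\subset\Bbb C^{m+1}$ and a hyperplane not containing it (cf. [Jo]). It is the complement of an ample divisor in $\Bbb P^m\times\check{\Bbb P}^m$, hence an affine variety. Its fiber over $\ell\in\Bbb P^m$ is an affine space modelled on $\operatorname{Hom}(\Bbb C^{m+1}/\ell,\ell)=\Omega^1_{\Bbb P^m,\ell}$. The pullback $\pi^*\Cal J$ is finite over $\Cal J$, so it is affine. The fiber product $\Cal A=\pi^*\Cal J\times_B\Lambda^{\oplus(n-2m)}$ is a vector bundle over $\pi^*\Cal J$, so it is affine too. In particular $\Cal A\to B$ has no holomorphic section, and its class in $H^1(B,E)$ is nonzero. \qed
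\enddemo

\proclaim{Theorem 4.2} There exist a Stein manifold $X$ of dimension $n$, a complete K\"ahler metric $\omega_X$ on $X$ of pinched negative curvature, and a harmonic embedding $f:B\to X$ with the following properties.
\newline (i) The map $f$ is a convex cocompact homotopy equivalence.
\newline (ii) It is not homotopic to any $\pm$holomorphic map.
\newline (iii) If $B$ has strongly negative curvature at some point, then $f$ is not pluriharmonic.
\newline (iv) There is a holomorphic map $p:X\to B$ such that $p\circ f$ is homotopic to the identity and $\omega_X-p^*\omega_B$ is exact.
\endproclaim
\demo{Proof} Let $b_0$ be a point of strongly negative curvature if there is one, and any point otherwise. Take $E$ and $\Cal A$ from Lemma 4.1, and $g_0$ from Proposition 3.1. Choose $\delta$ so small that the normal exponential map is a diffeomorphism up to radius $2\delta$, and that Proposition 3.1 (i) and (iii) apply there. Set
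$$
\Omega=\{d<\delta\},\qquad\Omega'=\{d\leq\delta/2\},\qquad r=d^2-\delta^2.
$$
Both $\Omega$ and $\Omega'$ retract by deformation onto $B$.

{\it Step 1: the complex structure.} Choose a smooth section $\sigma$ of $\Cal A$. For $t>0$, let $J_t$ be the pullback of the complex structure of $\Cal A$ under the diffeomorphism
$$
E\to\Cal A,\qquad v\mapsto\sigma(p(v))+t^{-1}v.
$$
The projection $p$ is $J_t$-holomorphic. If $\sigma_0$ is a local holomorphic section of $\Cal A$, then $v\mapsto v+t(\sigma-\sigma_0)(p(v))$ is a local biholomorphism from $J_t$ to the original structure $J_0$ of $E$. Hence $J_t\to J_0$ smoothly on compact sets as $t\to0$.

Define $\omega_t$ by formula (3.2), using the operators $\partial$ and $\bar\partial$ of $J_t$. For small $t$ it gives a K\"ahler metric $g_t$ near $\overline\Omega$, and $g_t\to g_0$. Thus $g_t$ has negative curvature on $\overline\Omega$, and $r$ is strictly convex for $g_t$ along $\partial\Omega$. The manifold $X=(\Omega,J_t)$ is a relatively compact, strictly pseudoconvex domain in the affine variety $\Cal A$. It is therefore Stein [Gr].

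{\it Step 2: the metric.} By Theorem 2.1, for small $\varepsilon$ (depending on $t$) the form
$$
\omega_X=\omega_t-\varepsilon\sqrt{-1}\,\partial\bar\partial\log(-r)
$$
defines a complete K\"ahler metric $G$ on $X$ with pinched negative curvature. Taking first $t$ and then $\varepsilon$ small, we can make $G$ as close as we wish to $g_0$ in $C^\infty(\Omega')$. In particular, we may assume that $\partial\Omega'$ is strictly convex for $G$. The preimage of $\Omega'$ in $\widetilde X$ is closed, connected and locally convex, so it is convex. The group $\pi_1(X)$ acts on it cocompactly.

{\it Step 3: the harmonic map.} The inclusion $\iota:B\to(\Omega,g_0)$ is totally geodesic, hence harmonic. Its Jacobi operator has the quadratic form
$$
\int_B\Big(|\nabla V|^2-\sum_i\langle R(V,e_i)e_i,V\rangle\Big),
$$
where $\{e_i\}$ is an orthonormal frame of $B$. This form is positive definite, since the curvature is negative. By the implicit function theorem, if $G$ is close enough to $g_0$ on $\Omega'$, there is a harmonic map $f:B\to(X,G)$ as close to $\iota$ in $C^2$ as we wish. It is an embedding homotopic to $\iota$. This proves (i) and (iv). Every $\pm$holomorphic map from $B$ to a Stein manifold is constant, which proves (ii).

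{\it Step 4: failure of pluriharmonicity.} Suppose that $B$ has strongly negative curvature at $b_0$. By Proposition 3.1 (ii), we may assume that $G$ has strongly negative curvature on $f(V_0)$, for some neighborhood $V_0$ of $b_0$ in $B$. In holomorphic coordinates on $V_0$, write
$$
U_j=df(\partial/\partial z^j)=Z_j+\overline W_j,\qquad Z_j,W_j\in T^{1,0}X.
$$
Since $f$ is close to $\iota$ and $J_t$ is close to $J_0$, the vectors $Z_j$ are linearly independent.

If $f$ were pluriharmonic, each $\overline U_k$ would be parallel in all $(1,0)$-directions. Then $R(U_j,U_k)\overline U_k=0$. By (1.2) and strong negativity,
$$
Z_j\otimes\overline W_k-Z_k\otimes\overline W_j=0
$$
for all $j,k$. As $m\geq2$, all the $W_j$ vanish. Thus $f$ is holomorphic on $V_0$, and hence on $B$ by Theorem 1.2 (d). This contradicts (ii). \qed
\enddemo

The undeformed tube separates the two curvature conditions at the level of complex manifolds.

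\proclaim{Theorem 4.3} For every $n\geq4$ there is a complex manifold of dimension $n$ which has a complete K\"ahler metric of pinched negative curvature, but has no K\"ahler metric of strongly negative curvature, complete or not.
\endproclaim
\demo{Proof} Let $B$ be a compact ball quotient of dimension two and let $E$ be as in Lemma 4.1. Let $X_0\subset E$ be the neighborhood of $B$ given by Theorem 3.2. The bundle $TX_0|_B=TB\oplus E$ has nonzero first cohomology.

Suppose that $g$ is a strongly negative K\"ahler metric on $X_0$, and use it to metrize $B$ and $TX_0|_B$. We argue as Calabi and Vesentini do in [CV]. Let $\mu\neq0$ be a harmonic $(0,1)$-form with values in $TX_0|_B$. Put $\mu_j=\mu(\bar e_j)$, where $\{e_j\}$ is a unitary frame of $B$. The Bochner--Kodaira--Nakano identity [De, Chapter VII] gives
$$
\aligned
0&=\|D'\mu\|^2+\int_B\sum_{j,k}\big\{P(e_j,\bar e_j,\mu_k,\bar\mu_k)-P(e_j,\bar e_k,\mu_j,\bar\mu_k)\big\}\\
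&=\|D'\mu\|^2+\int_BQ_g(e_1\otimes\bar\mu_2-e_2\otimes\bar\mu_1).
\endaligned
$$
Strong negativity forces $\mu_1=\mu_2=0$, a contradiction. \qed
\enddemo

\remark{Remark 4.1} The construction cannot be made with a bundle of smaller rank. If $E$ is Griffiths negative of rank less than $m$, then $H^1(B,E)=0$ by [LP]. The next section shows that no other construction can succeed either, when $B$ has strongly negative curvature.
\endremark

\heading{\bf 5. Siu type holomorphicity under negative sectional curvature}\endheading

In this section $X$ is a complete K\"ahler manifold of dimension $n$ whose sectional curvature is bounded above by a negative constant. After scaling, we take the bound to be $-1$. The first lemma is known (cf. [DK], [Sar]), and we include its proof.

\proclaim{Lemma 5.1} Suppose that $\pi_1(X)$ acts cocompactly on a nonempty closed convex invariant set $C\subset\widetilde X$. Then there are a Stein space $X_{\operatorname{St}}$ of dimension $n$ (unless $X$ is compact, when it is a point), a proper holomorphic surjection $\varrho:X\to X_{\operatorname{St}}$, and a compact analytic set $A\subset X$, such that $\varrho(A)$ is finite and $\varrho$ maps $X\setminus A$ biholomorphically onto $X_{\operatorname{St}}\setminus\varrho(A)$.
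\endproclaim
\demo{Proof} The function $\phi=\sinh\operatorname{dist}(\cdot,C)$ descends to a continuous exhaustion of $X$. Along unit speed geodesics it satisfies $\phi''\geq\phi$ in the weak sense (cf. [AB]). To see this, consider the quadrilateral formed by two points and their projections to $C$. By Reshetnyak's majorization theorem, it suffices to treat a convex set in the hyperbolic plane. There $\phi$ is a supremum of functions satisfying $\phi''=\phi$.

Consequently, near a point outside $C$, the function $\phi$ stays convex under small $C^2$ perturbations. Convex functions on a K\"ahler manifold are plurisubharmonic [GW]. So $\phi$ is strictly plurisubharmonic outside a compact subset of $X$, and the conclusion is Narasimhan's solution of the Levi problem [Na1]. \qed
\enddemo

\proclaim{Proposition 5.2} Suppose in addition that $X$ is homotopy equivalent to a closed oriented manifold of real dimension $2m>n$. Then $X$ contains an irreducible compact analytic set of dimension $m$ whose fundamental class generates $H_{2m}(X,\Bbb Z)$.
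\endproclaim
\demo{Proof} A Stein space of dimension at most $n$ has no integral homology above degree $n$ ([Na2], [Ham]). The set $A$ is a neighborhood retract, and collapsing $A$ in $X$ gives the same space as collapsing $\varrho(A)$ in $X_{\operatorname{St}}$. Therefore
$$
H_j(X,A;\Bbb Z)\cong H_j(X_{\operatorname{St}},\varrho(A);\Bbb Z)=0\qquad(j>n).
$$
Applying this with $j=2m$ and $j=2m+1$, we obtain
$$
H_{2m}(A,\Bbb Z)\cong H_{2m}(X,\Bbb Z)\cong\Bbb Z.\tag5.1
$$
If $A$ has a component of dimension $k$, then $\omega_X^k$ has positive integral over it. Hence $H^{2k}(X,\Bbb R)\neq0$, and so $k\leq m$. It follows that $H_{2m}(A,\Bbb Z)$ is freely generated by the $m$-dimensional irreducible components of $A$. By (5.1) there is exactly one of them, and its class is a generator. \qed
\enddemo

\proclaim{Theorem 5.3} Let $B$ be a compact K\"ahler manifold of dimension $m\geq2$ with strongly negative curvature, and suppose that $n\leq2m-1$. Then every convex cocompact map $f:B\to X$ is homotopic to a $\pm$holomorphic map. If $f$ is harmonic, then $f$ itself is $\pm$holomorphic.
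\endproclaim
\demo{Proof} Replace $X$ by its covering with fundamental group $f_*\pi_1(B)$. Both manifolds are aspherical, so $f$ becomes a homotopy equivalence. Let $h:X\to B$ be a homotopy inverse.

Let $A_1\subset X$ be the analytic set of Proposition 5.2. Choose a resolution $\nu:\widehat A\to A_1\subset X$ by blowing up smooth centers, so that $\widehat A$ is a compact K\"ahler manifold. The map $h\circ\nu$ has degree $\pm1$. By Theorem 1.2 (a) it is homotopic to a harmonic map $q:\widehat A\to B$, which has rank $2m\geq4$ somewhere. Now apply Theorem 1.2 (c), with $B$ as the target. After conjugating the complex structure of $B$ if necessary, $q$ is holomorphic. Having degree one, it is bimeromorphic and has connected fibers.

The map $\nu$ is homotopic to $f\circ q$. Its restriction to a fiber of $q$ is therefore null-homotopic, and lifts to $\widetilde X$. The squared distance from a point is strictly plurisubharmonic on $\widetilde X$, so this lift is constant. Hence
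$$
\nu=\varphi\circ q
$$
for a continuous map $\varphi:B\to X$. This map is holomorphic outside a proper analytic subset, and so it is holomorphic everywhere.

A map of degree one is surjective on fundamental groups. Since $\varphi\circ q$ and $f\circ q$ are homotopic, $\varphi$ and $f$ induce the same homomorphism up to conjugation. They are thus homotopic. Finally, $\varphi$ is harmonic and $\pi_1(B)$ is not cyclic. So if $f$ is harmonic, Theorem 1.2 (b) gives $f=\varphi$. \qed
\enddemo

In this range, $X$ also satisfies Siu's theorem for maps from arbitrary compact K\"ahler manifolds.

\proclaim{Corollary 5.4} Let $B$ be as in Theorem 5.3, let $n\leq2m-1$, and suppose that there is a convex cocompact homotopy equivalence $B\to X$. Let $F:Y\to X$ be a harmonic map from a compact K\"ahler manifold. If $F$ is nonzero on $H_l(Y,\Bbb R)$ for some $l\geq4$, then $F$ is $\pm$holomorphic.
\endproclaim
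\demo{Proof} Theorem 5.3 gives a $\pm$holomorphic homotopy equivalence $\varphi:B\to X$. So $F$ is homotopic to $\varphi\circ q$ for a harmonic map $q:Y\to B$. The map $q$ is nonzero on $H_l$, so it has rank at least four somewhere and is $\pm$holomorphic. By Theorem 1.2 (b), $F=\varphi\circ q$. \qed
\enddemo

Yau's conjecture predicts that a homotopy equivalence between negatively curved compact K\"ahler manifolds is homotopic to a $\pm$holomorphic map. We can confirm this along large totally geodesic submanifolds.

\proclaim{Corollary 5.5} Let $h:X\to X'$ be a homotopy equivalence between compact K\"ahler manifolds of dimension $n$ with negative sectional curvature. Let $\iota:B\to X$ be a totally geodesic holomorphic immersion of a compact manifold of dimension $m\geq2$, with $2m>n$. If the induced metric on $B$ has strongly negative curvature, then $h\circ\iota$ is homotopic to a $\pm$holomorphic map. In particular, for $n=3$ this holds for every compact totally geodesic complex surface.
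\endproclaim
\demo{Proof} The map $\iota$ lifts to an isometric embedding of universal covers, and $h$ lifts to a quasi-isometry. By Remark 1.1, $h\circ\iota$ is convex cocompact, and Theorem 5.3 applies. For $m=2$, strong negativity is automatic by [Zh2, Theorem 9.26]. \qed
\enddemo

Theorems 4.2 and 5.3 together give the main result.

\proclaim{Theorem 5.6} Let $B$ be a compact K\"ahler manifold of dimension $m\geq2$ with strongly negative curvature, and let $n\geq m$. The following statements are equivalent.
\newline (i) $n\leq2m-1$.
\newline (ii) Every convex cocompact harmonic map from $B$ to a complete K\"ahler manifold of dimension $n$, with sectional curvature bounded above by a negative constant, is $\pm$holomorphic.
\newline (iii) Every such map is pluriharmonic.
\endproclaim
\demo{Proof} Theorem 5.3 shows that (i) implies (ii), and (ii) clearly implies (iii). Theorem 4.2 shows that (iii) fails for $n\geq2m$. \qed
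\enddemo

\heading{\bf 6. $(H,\widetilde H)$-harmonic maps between Sasakian manifolds}\endheading

Let $\pi_M:M^{2m+1}\to B$ and $\pi_N:N^{2n+1}\to X$ be regular Sasakian manifolds, with $M$ compact. Thus they are principal circle bundles over K\"ahler manifolds, and their contact forms satisfy $d\theta=\pi_M^*\omega_B$ and $d\widetilde\theta=\pi_N^*\omega_X$. On each contact distribution, the Tanaka--Webster connection is the pullback of the Levi-Civita connection of the base. Conditions on the horizontal curvature are therefore the corresponding conditions on the base (cf. [Do, Example 1.1]).

Following [Do], a map $F:M\to N$ is $(H,\widetilde H)$-harmonic if it is critical for the horizontal energy under horizontal variations. It is foliated if it maps fibers into fibers, and it then induces a map $f:B\to X$.

\proclaim{Lemma 6.1 (cf. [Do])} If $N$ has non-positive horizontal sectional curvature, then every $(H,\widetilde H)$-harmonic map $M\to N$ is foliated. A foliated map is $(H,\widetilde H)$-harmonic, $(H,\widetilde H)$-pluriharmonic or $(H,\widetilde H)$-$\pm$holomorphic exactly when the induced map is harmonic, pluriharmonic or $\pm$holomorphic, respectively.
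\endproclaim
\demo{Proof} The first assertion is [Do, Theorem 8.2]. It is stated there for compact $N$, but its proof only integrates over $M$. For the second, $d\pi_M$ and $d\pi_N$ identify the horizontal differential of $F$ with $df$. By the description of the connections above, they also identify its horizontal covariant derivative with $\nabla df$. \qed
\enddemo

\proclaim{Theorem 6.2} Let $M^{2m+1}$, $m\geq2$, be a compact regular Sasakian manifold with strongly negative horizontal curvature.
\newline (i) Let $N^{2n+1}$ be a complete regular Sasakian manifold whose horizontal sectional curvature is bounded above by a negative constant, and let $n\leq2m-1$. Then every $(H,\widetilde H)$-harmonic map $M\to N$ whose induced map is convex cocompact is $(H,\widetilde H)$-holomorphic or $(H,\widetilde H)$-antiholomorphic.
\newline (ii) For every $n\geq2m$, there is such a manifold $N^{2n+1}$, with pinched negative horizontal curvature, and an $(H,\widetilde H)$-harmonic homotopy equivalence $M\to N$ whose induced map is a convex cocompact embedding, but which is not $(H,\widetilde H)$-pluriharmonic. In particular, this map is neither $(H,\widetilde H)$-holomorphic nor $(H,\widetilde H)$-antiholomorphic.
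\endproclaim
\demo{Proof} Part (i) follows from Lemma 6.1 and Theorem 5.3.

For (ii), take $X$, $p$ and $f$ from Theorem 4.2, and write $\omega_X=p^*\omega_B+d\beta$ with $\beta$ a real $1$-form. Let $N=p^*M$, with the connection form $\widetilde\theta$ obtained by adding $\pi_N^*\beta$ to the pullback of $\theta$. Then $d\widetilde\theta=\pi_N^*\omega_X$. Lifting the complex structure of $X$ to $\ker\widetilde\theta$ makes $N$ a complete regular Sasakian manifold.

Since $p\circ f$ is homotopic to the identity, the circle bundles $f^*N$ and $M$ are isomorphic. Hence $f$ lifts to a bundle map $F:M\to N$, which is a homotopy equivalence. By Lemma 6.1 and Theorem 4.2, it has the stated properties. \qed
\enddemo

\remark{Remark 6.1} The proofs of the pluriharmonicity and holomorphicity theorems [Do, Theorems 8.3 and 8.4] do not use compactness of the target. Theorem 6.2 (ii) shows that, in this generality, their curvature hypotheses cannot be replaced by negativity of the horizontal sectional curvature.
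\endremark

\Refs
\widestnumber\key{HCWZ}
\ref\key AB\by S. Alexander and R. Bishop\paper $\Cal FK$-convex functions on metric spaces\jour Manuscripta Math.\vol110\yr2003\pages115--133\endref
\ref\key An\by M. Anderson\paper Metrics of negative curvature on vector bundles\jour Proc. Amer. Math. Soc.\vol99\yr1987\pages357--363\endref
\ref\key Bo\by B. Bowditch\paper Geometrical finiteness with variable negative curvature\jour Duke Math. J.\vol77\yr1995\pages229--274\endref
\ref\key Ca\by E. Calabi\paper M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes\jour Ann. Sci. \'Ecole Norm. Sup.\vol12\yr1979\pages269--294\endref
\ref\key CM\by H.-D. Cao and N. Mok\paper Holomorphic immersions between compact hyperbolic space forms\jour Invent. Math.\vol100\yr1990\pages49--61\endref
\ref\key CV\by E. Calabi and E. Vesentini\paper On compact, locally symmetric K\"ahler manifolds\jour Ann. of Math.\vol71\yr1960\pages472--507\endref
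\ref\key CY\by S.-Y. Cheng and S.-T. Yau\paper On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation\jour Comm. Pure Appl. Math.\vol33\yr1980\pages507--544\endref
\ref\key De\by J.-P. Demailly\book Complex Analytic and Differential Geometry\publ online book\endref
\ref\key DK\by S. Dey and M. Kapovich\paper A note on complex-hyperbolic Kleinian groups\paperinfo arXiv:2001.04012\endref
\ref\key Do\by Y. Dong\paper On $(H,\widetilde H)$-harmonic maps between pseudo-Hermitian manifolds\paperinfo arXiv preprint, October 2016\endref
\ref\key ES\by J. Eells and J. H. Sampson\paper Harmonic mappings of Riemannian manifolds\jour Amer. J. Math.\vol86\yr1964\pages109--160\endref
\ref\key Gr\by H. Grauert\paper On Levi's problem and the imbedding of real-analytic manifolds\jour Ann. of Math.\vol68\yr1958\pages460--472\endref
\ref\key GW\by R. E. Greene and H. Wu\paper On the subharmonicity and plurisubharmonicity of geodesically convex functions\jour Indiana Univ. Math. J.\vol22\yr1973\pages641--653\endref
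\ref\key Ham\by H. Hamm\paper Zum Homotopietyp Steinscher R\"aume\jour J. Reine Angew. Math.\vol338\yr1983\pages121--135\endref
\ref\key Har\by P. Hartman\paper On homotopic harmonic maps\jour Canad. J. Math.\vol19\yr1967\pages673--687\endref
\ref\key HCWZ\by Y. Hao, M. Chen, A. Wang and B. Zhang\paper The curvature estimation of the complete K\"ahler-Einstein metrics on the disk bundles\paperinfo arXiv:2609.14482\endref
\ref\key Jo\by J.-P. Jouanolou\paper Une suite exacte de Mayer-Vietoris en K-th\'eorie alg\'ebrique\inbook Lecture Notes in Math. 341\publ Springer\yr1973\pages293--316\endref
\ref\key Kl\by P. Klembeck\paper K\"ahler metrics of negative curvature, the Bergman metric near the boundary, and the Kobayashi metric on smooth bounded strictly pseudoconvex sets\jour Indiana Univ. Math. J.\vol27\yr1978\pages275--282\endref
\ref\key LP\by J. Le Potier\paper Annulation de la cohomologie \`a valeurs dans un fibr\'e vectoriel holomorphe positif de rang quelconque\jour Math. Ann.\vol218\yr1975\pages35--53\endref
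\ref\key Na1\by R. Narasimhan\paper The Levi problem for complex spaces II\jour Math. Ann.\vol146\yr1962\pages195--216\endref
\ref\key Na2\by R. Narasimhan\paper On the homology groups of Stein spaces\jour Invent. Math.\vol2\yr1967\pages377--385\endref
\ref\key Sam\by J. H. Sampson\paper Applications of harmonic maps to K\"ahler geometry\jour Contemp. Math.\vol49\yr1986\pages125--134\endref
\ref\key Sar\by W. Sarem\paper Holomorphic functions on geometrically finite quotients of the ball\paperinfo arXiv:2411.16620\endref
\ref\key Si\by Y.-T. Siu\paper The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds\jour Ann. of Math.\vol112\yr1980\pages73--111\endref
\ref\key Wa\by X. Wang\paper Holomorphic bisectional curvature on total spaces of holomorphic vector bundles\paperinfo arXiv:2610.15271\endref
\ref\key Yan\by X. Yang\paper RC-positivity and the generalized energy density I: Rigidity\paperinfo arXiv:1810.03276\endref
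\ref\key Yau\by S.-T. Yau\paper Problem section\inbook Seminar on Differential Geometry, Ann. of Math. Stud. 102\yr1982\pages669--706\endref
\ref\key Zh1\by F. Zheng\paper First Pontrjagin form, rigidity and strong rigidity of nonpositively curved K\"ahler surface of general type\jour Math. Z.\vol220\yr1995\pages159--169\endref
\ref\key Zh2\by F. Zheng\book Complex Differential Geometry\bookinfo AMS/IP Stud. Adv. Math. 18\yr2000\endref
\endRefs
\enddocument
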